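\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{indentfirst}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ind}{Ind}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\title{The Semiprimitivity of Group Algebras\\ and Steinberg Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a torsion-free group $G$ and a field $K$ of characteristic zero, we prove that the group algebra $KG$ has zero Jacobson radical. This settles the torsion-free case of the semiprimitivity problem in characteristic zero. We deduce it from an intersection theorem, valid for all groups in characteristic zero and for all groups without elements of order $p$ in characteristic $p$: every nonzero ideal contained in the Jacobson radical meets the group algebra of an amenable subgroup. The general problem is thereby reduced to finitely generated amenable groups. As an application, in characteristic zero the Steinberg algebra of an ample groupoid with torsion-free isotropy is semiprimitive, and its elements are separated by the simple modules induced from isotropy groups.
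\end{abstract}

\section{Introduction}

The Effros--Hahn conjecture \cite{EffrosHahn} predicts that the primitive ideals of a crossed product C*-algebra come from isotropy groups by induction. Much of its force is due to the fact that every closed ideal of a C*-algebra is an intersection of primitive ones. Pure algebra has no such principle. Even for the zero ideal of a group algebra one meets an old open question, the \emph{semiprimitivity problem}: if $K$ is a field of characteristic zero and $G$ is a group, is the Jacobson radical $\Jac(KG)$ equal to zero?

Rickart \cite{Rickart} gave a positive answer for the complex numbers in 1950. Amitsur \cite{Amitsur} extended it in 1959 to all fields that are not algebraic over $\Q$, and showed that everything else depends on the case $K=\Q$. That case has since been settled for special classes, such as locally finite, solvable, linear, residually finite and unique product groups; see \cite{PassmanBook}. A second line of work proves that $KG$ is even primitive when $G$ contains sufficiently many free subgroups. It begins with Formanek \cite{Formanek} and includes the results of Alexander and Nishinaka \cite{AlexanderNishinaka}, of Abbott and Dahmani \cite{AbbottDahmani} on acylindrically hyperbolic groups, and of Flores \cite{Flores1,Flores2} on extremely proximal actions and Ozawa's property PHP.

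To our knowledge, the problem has remained open for torsion-free groups. For these, a positive answer would follow from the unit conjecture, or from the Kadison--Kaplansky conjecture. However, the former was disproved by Gardam \cite{Gardam1,Gardam2}, and a counterexample to the latter has been announced in \cite{OpenAI}.

The same question underlies the ideal theory of Steinberg algebras. Extending work of Dokuchaev and Exel \cite{DokuchaevExel}, Demeneghi \cite{Demeneghi} proved that every ideal of a Steinberg algebra is an intersection of ideals induced from isotropy groups; see also \cite{Steinberg3}. These induced ideals need not be primitive, and to replace them by primitive ones we need semiprimitivity at the level of the isotropy. For this reason, Steinberg's extension \cite{Steinberg2} of Amitsur's theorem to ample groupoids again excludes the fields algebraic over $\Q$.

In this paper we prove that \emph{the group algebra of every torsion-free group over every field of characteristic zero is semiprimitive}. This is Theorem (\ref{MainResult}). Most of the work goes into a statement that allows torsion and applies in every characteristic, Theorem (\ref{Reduction}): \emph{if $K$ has characteristic zero, or if it has characteristic $p$ and $G$ has no element of order $p$, then every nonzero ideal of $KG$ contained in $\Jac(KG)$ has nonzero intersection with $KH$ for some finitely generated amenable subgroup $H$}. We do not settle the semiprimitivity problem for all groups. What remains of it is the case of finitely generated amenable groups which are not virtually torsion-free.

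The paper has four parts. In the first, we work with modules graded by a group that has a free orbit in one of its boundaries, and we construct square matrices which triple the number of homogeneous components of every vector. Adding a scalar to such a matrix never produces an invertible one. The construction combines a counting version of Powers' averaging argument \cite{Powers}, in the boundary form developed in \cite{KalantarKennedy,BKKO,Haagerup,Kennedy}, with a quantitative version of Bartholdi's linear cellular automata \cite{Bartholdi}.

The second part studies elements of an ideal which meet as few cosets of a normal subgroup as possible. The techniques are classical, namely the $\Delta$-method \cite[Chapter 4]{PassmanBook} and the analysis of elements of minimal length in crossed products \cite{MontgomeryPassman}.

The third part contains the main new step. One would like to divide $G$ by its amenable radical and apply the first part to the Furstenberg boundary. Le Boudec \cite{LeBoudec} showed, however, that the resulting action need not be free. Its isotropy groups are amenable but not normal, so the second part does not apply to them either. We pass to an ultrapower of $G$, where the isotropy groups do give rise to normal subgroups, and we minimize the number of cosets over all subgroups of the ultrapower at once. A minimizer descends to $G$, and the boundary action attached to it is forced to have a free orbit. This proves (\ref{Reduction}). Amenable torsion-free groups are then handled by a short spectral argument, based on the theorem of Higson and Kasparov \cite{HigsonKasparov}.

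In the last part we combine these results with Demeneghi's theorem and obtain applications to Steinberg algebras and to inverse semigroup algebras.

\section{Boundaries and expanding matrices}

In this section we construct the matrices that will witness that an ideal is not contained in the Jacobson radical. All groups are discrete, and $1$ denotes the identity element of any group.

\subsection{Boundary actions}

Given a compact Hausdorff space $X$, we write $\Prob(X)$ for the weak* compact space of Radon probability measures on $X$. Recall that $\mu\mapsto\mu(U)$ is lower semicontinuous for every open set $U\subseteq X$.

\begin{definition}
Let $Q$ be a group acting by homeomorphisms on a nonempty compact Hausdorff space $X$. We say that $X$ is a \emph{$Q$-boundary} if the closure of each $Q$-orbit in $\Prob(X)$ contains all point masses. A point $x\in X$ is \emph{free} if its isotropy group $Q_x$ is trivial.
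\end{definition}

Every orbit in a boundary is dense. A boundary of an amenable group carries an invariant probability measure, and is therefore a single point. In particular, a nontrivial group having a boundary with a free point is not amenable.

\begin{lemma}\label{Compression}
Let $X$ be a $Q$-boundary, let $U\subseteq X$ be nonempty and open, and let $\varepsilon>0$. There is a finite set $P\subseteq Q$ such that, for each $\mu\in\Prob(X)$, some $g\in P$ satisfies $\mu(g^{-1}U)>1-\varepsilon$.
\end{lemma}

\begin{proof}
The set $\{\mu:\mu(U)>1-\varepsilon\}$ is open and contains a point mass, so it meets every orbit. Its translates therefore cover $\Prob(X)$, and finitely many of them suffice.
\end{proof}

The only other fact we need about boundaries is the following property of the Furstenberg boundary \cite[Proposition 2.7]{BKKO}.

\begin{proposition}\label{Furstenberg}
Every group $Q$ has a boundary all of whose isotropy groups are amenable.
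\end{proposition}

\subsection{Expanding matrices}

\textbf{In this subsection $K$ is an infinite field, $Q$ is a group, $\A$ is a unital $K$-algebra, and $M$ is a left $\A$-module with a vector space decomposition $M=\bigoplus_{q\in Q}M_q$.}

We say that $w\in\A$ has \emph{degree} $s\in Q$ if $wM_q\subseteq M_{sq}$ for all $q\in Q$.

\textbf{We assume that, for each $s\in Q$, we are given an element $w_s\in\A$ of degree $s$ which acts injectively on $M$.}

Matrices over $\A$ act on columns with entries in $M$. A column $\xi\in M^n$ is uniquely a finite sum $\sum_q\xi_q$ with $\xi_q\in M_q^n$, and we put
$$
\Deg(\xi)=\{q\in Q:\xi_q\neq0\},\qquad \|\xi\|=|\Deg(\xi)|.
$$
Clearly $\|\xi+\eta\|\leq\|\xi\|+\|\eta\|$, and $\|\xi\|=0$ only if $\xi=0$. Moreover, $\Deg(w_s\xi)=s\Deg(\xi)$.

\begin{lemma}\label{Averaging}
Suppose that some $Q$-boundary has a free point. Let $a=u_1+\dots+u_k\in\A$, where $u_1$ has degree $1$ and acts injectively on $M$, while $u_i$ has degree $q_i\neq1$ for $i\geq2$. Then there is a finite set $P\subseteq Q$ such that
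$$
\max_{g\in P}\|aw_g\xi\|\geq\tfrac12\|\xi\|
$$
for all $n\geq1$ and all $\xi\in M^n$.
\end{lemma}

\begin{proof}
Let $x$ be a free point of a boundary $X$. Choose an open neighborhood $U$ of $x$ such that $q_iU\cap U=\emptyset$ for $i\geq2$, and let $P$ be given by (\ref{Compression}) for $\varepsilon=1/(2k)$.

Let $\xi\neq0$ and $F=\Deg(\xi)$. Applying (\ref{Compression}) to the measure $|F|^{-1}\sum_{q\in F}\delta_{qx}$, we find $g\in P$ for which the sets
$$
F_1=\{q\in gF:qx\in U\},\qquad F_2=gF\setminus F_1
$$
satisfy $|F_2|<|F|/(2k)$. Put $\eta=w_g\xi$, so that $\Deg(\eta)=F_1\cup F_2$.

Take $q\in F_1\setminus\bigcup_{i\geq2}q_iF_2$. For $i\geq2$, the element $q_i^{-1}q$ is not in $F_2$. It is not in $F_1$ either, because $q_i^{-1}qx$ lies in $q_i^{-1}U$, which is disjoint from $U$. Hence
$$
(a\eta)_q=u_1\eta_q+\sum_{i\geq2}u_i\eta_{q_i^{-1}q}=u_1\eta_q\neq0.
$$
There are at least $|F|-k|F_2|\geq|F|/2$ such elements $q$.
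\end{proof}

The lemma provides a tall matrix which shrinks no vector by more than a factor of two. To make it square we need a wide matrix which expands every vector. Bartholdi \cite{Bartholdi} constructed wide injective matrices over group algebras of nonamenable groups, and the next proof adapts his construction.

\begin{lemma}\label{Expander}
Suppose that $Q$ is not amenable. Given $m\geq1$ and $C>0$, there are $n\geq1$ and an $n\times mn$ matrix $\beta$ over $\A$ such that $\|\beta\eta\|\geq C\|\eta\|$ for all $\eta\in M^{mn}$.
\end{lemma}

\begin{proof}
By F\o lner's criterion there is a finite set $S_0\subseteq Q$ with $|S_0F|\geq2|F|$ for all finite $F\subseteq Q$. Put
$$
S=S_0^j,\qquad \sigma=|S|,\qquad h=1+\frac12+\dots+\frac1\sigma .
$$
Since $h\leq1+j\log|S_0|$, we may fix $j$ so large that $2^j\geq mh+C$. Then
\begin{equation}\label{Isoperimetric}
|SF|\geq(mh+C)|F|
\end{equation}
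for all finite $F\subseteq Q$.

Let $T_1,\dots,T_n$ be a list of the nonempty subsets of $S$ in which each subset $T$ occurs $(|T|-1)!\,(\sigma-|T|)!$ times. Its length is
$$
n=\sum_{t=1}^{\sigma}\binom{\sigma}{t}(t-1)!\,(\sigma-t)!=\sigma!\,h.
$$
We claim that, for every nonempty $S'\subseteq S$,
\begin{equation}\label{Isolation}
\big|\{i:|T_i\cap S'|=1\}\big|=\sigma!.
\end{equation}
Indeed, assign to each linear ordering of $S$ its initial segment ending at the first element of $S'$. The sets obtained are those $T$ with $|T\cap S'|=1$, and each of them comes from exactly $(|T|-1)!\,(\sigma-|T|)!$ orderings.

Choose distinct scalars $\lambda_{i,s}\in K$, for $1\leq i\leq n$ and $s\in S$, and consider the rows
$$
\varphi_{i,s}=\big(1,\lambda_{i,s},\dots,\lambda_{i,s}^{mn-1}\big).
$$
Any $mn$ of them form an invertible matrix. So a nonzero column $\zeta\in M^{mn}$ satisfies $\varphi_{i,s}\zeta=0$ for fewer than $mn$ pairs $(i,s)$. Let $\beta$ be the matrix whose $i$-th row is $\sum_{s\in T_i}w_s\varphi_{i,s}$.

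Given $\eta\in M^{mn}$, put $F=\Deg(\eta)$ and $E=\Deg(\beta\eta)$. For $y\in SF\setminus E$, the set $S_y=\{s\in S:s^{-1}y\in F\}$ is nonempty. If $T_i\cap S_y=\{s\}$, then the $i$-th entry of $(\beta\eta)_y=0$ equals $w_s\varphi_{i,s}\eta_{s^{-1}y}$, and so $\varphi_{i,s}\eta_{s^{-1}y}=0$. Thus $(y,i)\mapsto(s^{-1}y,i,s)$ is an injective map from the set of such pairs $(y,i)$ into
$$
\{(q,i,s):q\in F,\ \varphi_{i,s}\eta_q=0\}.
$$
The latter set has at most $mn|F|$ elements. By (\ref{Isolation}),
$$
\sigma!\,\big(|SF|-|E|\big)\leq mn|F|=\sigma!\,mh|F|,
$$
and (\ref{Isoperimetric}) gives $|E|\geq C|F|$.
\end{proof}

\begin{proposition}\label{Square}
Suppose that $Q$ is nontrivial and has a boundary with a free point, and let $a$ be as in (\ref{Averaging}). Then there are $n\geq1$ and $c\in M_n(\A a\A)$ such that
$$
\|(\lambda+c)\xi\|\geq2\|\xi\|
$$
for all $\lambda\in K$ and all $\xi\in M^n$.
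\end{proposition}

\begin{proof}
Let $P$ be given by (\ref{Averaging}). As $Q$ is not amenable, (\ref{Expander}) provides $n$ and $\beta$ for $m=|P|$ and $C=6$. Let $\alpha$ be the $mn\times n$ matrix obtained by stacking the blocks $aw_gI_n$, for $g\in P$. Then $\|\alpha\xi\|\geq\|\xi\|/2$, so $c=\beta\alpha$ satisfies $\|c\xi\|\geq3\|\xi\|$. The result follows because $\|c\xi\|\leq\|(\lambda+c)\xi\|+\|\xi\|$.
\end{proof}

\section{Elimination process}

We now turn to group algebras, and look inside an ideal for elements to which (\ref{Square}) can be applied. Ideals are always two-sided.

\subsection{Group algebras and their radicals}

An algebra $R$ is \emph{semiprimitive} if its Jacobson radical $\Jac(R)$, the intersection of its primitive ideals, is zero. If $R$ is unital, an ideal $I$ lies in $\Jac(R)$ exactly when every element of $1+I$ is right invertible. In that case $1+c$ is invertible for every square matrix $c$ over $I$.

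\begin{definition}
A group $G$ is \emph{non-modular} over a field $K$ if either $K$ has characteristic zero, or $K$ has characteristic $p$ and $G$ has no element of order $p$.
\end{definition}

This property passes to subgroups. We use it only through the following classical theorem; see \cite{PassmanNil} and \cite[Section 2.3]{PassmanBook}.

\begin{theorem}\label{NoNil}
If $G$ is non-modular over $K$, then $KG$ has no nonzero nil ideal.
\end{theorem}

For a subgroup $H\leq G$, let $\pi_H:KG\to KH$ be the map that deletes the coefficients outside $H$. It is a map of $KH$-bimodules. The next lemma is standard.

\begin{lemma}\label{Standard}
Let $H\leq G$, and let $\bar K$ be an algebraic closure of $K$.
\begin{enumerate}[(i)]
\item A matrix over $KH$ which is invertible over $KG$ is invertible over $KH$. In particular, $\Jac(KG)\cap KH\subseteq\Jac(KH)$.
\item $\bar K\otimes_K\Jac(KG)\subseteq\Jac(\bar KG)$.
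\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply $\pi_H$ to the entries of the inverse. For (ii), each element $z$ of the ideal $\bar K\otimes\Jac(KG)$ lies in $F\otimes\Jac(KG)$ for some finite extension $F$ of $K$. A basis of $F$ over $K$ is a basis of the right $KG$-module $FG$, and in this basis left multiplication by $z$ is given by a matrix over $\Jac(KG)$. So left multiplication by $1+z$ is bijective on $FG$, and $1+z$ is right invertible.
\end{proof}

\subsection{Minimal elements}

\textbf{In this subsection $\Lambda$ is a group which is non-modular over $K$, $N$ is a normal subgroup of $\Lambda$, and $I$ is an ideal of $K\Lambda$.}

The algebra $K\Lambda$ is graded by $\Lambda/N$. We write $a=\sum_qa_q$, where $a_q$ is supported on the coset $q$, so that $a_1\in KN$. The \emph{degrees} of $a$ are the cosets $q$ with $a_q\neq0$, and their number is the \emph{length} $\ell_N(a)$.

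\begin{definition}
An element $a\in I$ is \emph{$N$-minimal} in $I$ if $1\in\supp(a)$ and no nonzero element of $I$ has smaller length.
\end{definition}

We show first that the degrees of a minimal element have representatives which almost centralize $N$. The proof uses B.~H.~Neumann's lemma \cite{Neumann}, by which a group is never the union of finitely many cosets of subgroups of infinite index.

\begin{lemma}\label{AlmostCentral}
Let $a$ be $N$-minimal in $I$, and let $q$ be a degree of $a$. Then there is $d\in\supp(a_q)$ whose centralizer $C_N(d)$ has finite index in $N$.
\end{lemma}

\begin{proof}
Consider the subgroup $D=\{g\in\Lambda:[N:C_N(g)]<\infty\}$, and put
$$
u=a_1,\qquad v=a_q,\qquad u_0=\pi_D(u).
$$
Since $1\in\supp(u)$, the element $u_0\in K[N\cap D]$ is nonzero. Assume, for a contradiction, that $\supp(v)\cap D=\emptyset$.

For $r\in N$, the element $ura-aru$ lies in $I$, its degrees are among those of $a$, and its component of degree $1$ vanishes. By minimality it is zero, so
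\begin{equation}\label{Identity}
urv=vru\qquad\text{for all }r\in N.
\end{equation}
Let $C$ be the centralizer of $\supp(u_0)$ in $N$. It has finite index in $N$. Fix $y\in N$. Taking $r=xy$ in (\ref{Identity}) and multiplying on the left by $x^{-1}$, we get
$$
u_0yv=(x^{-1}vx)\,yu-\big(x^{-1}(u-u_0)x\big)\,yv\qquad\text{for all }x\in C.
$$
Suppose that the support of the left-hand side contains an element $z$. Then, for every $x\in C$, there are
$$
g\in\supp(v)\cup\supp(u-u_0),\qquad h\in\supp(yu)\cup\supp(yv)
$$
such that $x^{-1}gx=zh^{-1}$. For fixed $g$ and $h$, the solutions $x\in C$ form either the empty set or a coset of $C_C(g)$. This subgroup has infinite index in $C$, because $g\notin D$. We have contradicted Neumann's lemma, and so $u_0yv=0$.

As $u_0y\in KN$, it follows that $u_0ya\in I$ is shorter than $a$. Hence $u_0ya=0$, and in particular $u_0yu=0$, for every $y\in N$. Taking $y\in N\cap D$ and applying $\pi_D$, we obtain $u_0yu_0=0$. So $u_0$ generates a nonzero ideal of square zero in $K[N\cap D]$, which contradicts (\ref{NoNil}).
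\end{proof}

The homogeneous components of a minimal element may be zero divisors. The next lemma finds an element with the same degrees whose components all become injective on one nonzero module.

\begin{lemma}\label{Commuting}
Let $a$ be $N$-minimal in $I$, with degrees $q_1=1,q_2,\dots,q_k$. Then there are a non-nilpotent element $b\in KN$ and homogeneous elements $u_i,v_i\in K\Lambda$, of degrees $q_i$ and $q_i^{-1}$ respectively, such that
\begin{enumerate}[(i)]
\item $u_1=b$ and $u_1+\dots+u_k\in I$;
\item $u_i$ and $v_i$ commute with $b$;
\item $u_iv_i=v_iu_i=b^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $R=KN$, and let $E$ be the $R$-bimodule of all elements of $I$ whose degrees are among $q_1,\dots,q_k$. By minimality, the map taking the component of degree $q_i$ is injective on $E$. Let $E_i$ be its image. Then $B=E_1$ is a nonzero ideal of $R$, and we obtain $R$-bimodule isomorphisms $\phi_i:B\to E_i$, with $\phi_1$ the identity, such that
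$$
\phi_1(r)+\dots+\phi_k(r)\in I\qquad\text{for all }r\in B.
$$

Choose $t_i\in\Lambda$ in the coset $q_i$. Since $t_i$ normalizes $R$, the set $B_i=E_it_i^{-1}$ is an ideal of $R$. It is isomorphic to $B$ as a left $R$-module, so it has the same left annihilator. If $B'\subseteq B$ is a nonzero ideal of $R$, then $B'B\supseteq(B')^2\neq0$ by (\ref{NoNil}), and therefore
$$
0\neq B'B_i\subseteq B'\cap B_i.
$$
By induction, $B\cap B_1\cap\dots\cap B_k\neq0$. Using (\ref{NoNil}) again, we choose a non-nilpotent element $b$ of this ideal. Define
$$
u_i=\phi_i(b),\qquad r_i=\phi_i^{-1}(bt_i),\qquad v_i=r_it_i^{-1}.
$$

Item (i) is clear. Next, $bu_i=\phi_i(b^2)=u_ib$. The elements $br_i$ and $r_i(t_i^{-1}bt_i)$ of $B$ are both sent to $b^2t_i$ by $\phi_i$. They are therefore equal, which says that $bv_i=v_ib$. This proves (ii). For (iii), we have
$$
u_iv_i=\phi_i(br_i)t_i^{-1}=b\,\phi_i(r_i)t_i^{-1}=b^2.
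$$
Finally, $t_i^{-1}u_i\in R$, so $v_iu_i=r_i(t_i^{-1}u_i)$ lies in $B$, and
$$
\phi_i(v_iu_i)=\phi_i(r_i)\,t_i^{-1}u_i=bu_i=\phi_i(b^2).
$$
Hence $v_iu_i=b^2$.
\end{proof}

\begin{proposition}\label{FreeCase}
Suppose that $K$ is infinite, and that $Q=\Lambda/N$ is nontrivial and has a boundary with a free point. Suppose also that $I$ has an $N$-minimal element whose degrees generate $Q$. Then there are $n\geq1$ and $c\in M_n(I)$ such that, for every $\lambda\in K$, the matrix $\lambda+c$ is not invertible in $M_n(K\Lambda)$.
\end{proposition}

\begin{proof}
Take $b$, $u_i$ and $v_i$ from (\ref{Commuting}), and let $\A$ be the centralizer of $b$ in $K\Lambda$. The subspace
$$
Z=\{\xi\in K\Lambda:b^j\xi=0\text{ for some }j\geq1\}
$$
is invariant under left multiplication by $\A$. It is $Q$-graded because $b\in KN$, and $1\notin Z$ because $b$ is not nilpotent. So $M=K\Lambda/Z$ is a left $\A$-module with a decomposition indexed by $Q$, and $b$ acts injectively on it.

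By (\ref{Commuting}), the elements $u_i$ and $v_i$ belong to $\A$ and act injectively on $M$. Since the $q_i$ generate $Q$, for each $s\in Q$ some product $w_s$ of these elements has degree $s$. We may thus apply (\ref{Square}) to the element $u_1+\dots+u_k$ of $I\cap\A$. We obtain $c\in M_n(I\cap\A)$ such that $\|(\lambda+c)\xi\|\geq2\|\xi\|$ for all $\lambda\in K$ and $\xi\in M^n$. In particular, $\|(\lambda+c)\xi\|$ never equals $1$.

If $\lambda+c$ were invertible, there would be a column $\xi\in(K\Lambda)^n$ with $(\lambda+c)\xi=(1,0,\dots,0)^T$. Its image $\bar\xi\in M^n$ would satisfy $\|(\lambda+c)\bar\xi\|=1$, a contradiction.
\end{proof}

\section{The semiprimitivity theorem}

In this section we show that (\ref{FreeCase}) applies, inside a suitable subgroup, to every nonzero ideal that avoids the amenable subgroups. We then treat amenable groups and obtain the main result.

\subsection{Configurations}

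\textbf{In this subsection $G$ is a group which is non-modular over $K$, $I$ is a nonzero ideal of $KG$, and $\U$ is a nonprincipal ultrafilter on $\mathbb N$.}

The expression ``for almost all $m$'' refers to $\U$. Let $G^{\U}$ be the ultrapower of $G$, which contains $G$ as the subgroup of constant sequences. It is again non-modular over $K$.

For each $g\in G^{\U}$ we fix a representing sequence $(g(m))_m$, taken to be constant if $g\in G$. For $a=\sum_g\lambda_gg$ in the ordinary group algebra $K[G^{\U}]$, we put $a(m)=\sum_g\lambda_g\,g(m)\in KG$. Supports are finite, so for given $a$ and $a'$ we have $(aa')(m)=a(m)a'(m)$ for almost all $m$. Likewise, $g\mapsto g(m)$ is a bijection from $\supp(a)$ onto $\supp(a(m))$ for almost all $m$. It follows that
$$
I^{\U}=\{a\in K[G^{\U}]:a(m)\in I\text{ for almost all }m\}
$$
is an ideal of $K[G^{\U}]$, and that $I^{\U}\cap KG=I$.

\begin{definition}
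A subgroup $N\leq G^{\U}$ is \emph{small} if, for every finite set $S\subseteq N$, the subgroup $\langle s(m):s\in S\rangle$ of $G$ is amenable for almost all $m$.

A \emph{configuration} is a triple $(\Lambda,N,a)$, where $\Lambda\leq G^{\U}$, $N$ is a small normal subgroup of $\Lambda$, and $a\in I^{\U}\cap K\Lambda$ has $1$ in its support. Its \emph{length} is $\ell_N(a)$.
\end{definition}

Amenable subgroups of $G$ are small. Multiplying by a group element, we can move $1$ into the support of any nonzero element without changing its length. In particular, there is a configuration of the form $(G,\{1\},a)$.

\textbf{We denote by $k$ the least length of a configuration.}

By the same translation argument, if $(\Lambda,N,a)$ is a configuration of length $k$, then $a$ is $N$-minimal in the ideal $I^{\U}\cap K\Lambda$ of $K\Lambda$.

We begin by showing that the least length is attained inside $G$. Recall that the \emph{amenable radical} of a group is its largest amenable normal subgroup. The quotient by it has no nontrivial amenable normal subgroup.

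\begin{proposition}\label{Descent}
There is a configuration $(L,N,a)$ of length $k$ in which $L\leq G$ is generated by $\supp(a)$ and $N$ is the amenable radical of $L$.
\end{proposition}

\begin{proof}
Start with any configuration $(\Lambda,N',a')$ of length $k$. By (\ref{AlmostCentral}) we can write
$$
a'=r_1d_1+\dots+r_kd_k,\qquad r_i\in KN',\quad d_i\in\Lambda,
$$
where the centralizer $C$ of $\{d_1,\dots,d_k\}$ in $N'$ has finite index. Choose a finite set $T\subseteq N'$ with $N'=TC$. Then choose a finite set $C_0\subseteq C$ such that $TC_0$ contains the supports of the $r_i$, as well as all the elements $d_itd_i^{-1}$ and $d_i^{-1}td_i$ with $t\in T$. Put $S=T\cup C_0$. Since the $d_i$ centralize $C_0$, each of the finitely many elements of
$$
\bigcup_{i=1}^k\big(\supp(r_i)\cup d_iSd_i^{-1}\cup d_i^{-1}Sd_i\big)
$$
is a product of at most two elements of $S$.

These finitely many relations hold in almost every coordinate. We may therefore fix $m$ such that the subgroup $H=\langle s(m):s\in S\rangle$ of $G$ and the element $a=a'(m)$ have the following properties:
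\begin{itemize}
\item $H$ is amenable and is normalized by $d_1(m),\dots,d_k(m)$;
\item $a\in I$ and $1\in\supp(a)\subseteq Hd_1(m)\cup\dots\cup Hd_k(m)$.
\end{itemize}
The group $L=\langle\supp(a)\rangle$ normalizes $H$, so $H\cap L$ is contained in the amenable radical $N$ of $L$. Two elements of $L$ in the same coset of $H$ are in the same coset of $H\cap L$, whence $\ell_N(a)\leq k$. Since $(L,N,a)$ is a configuration, equality holds.
\end{proof}

The next proof is the reason for allowing configurations outside $G$.

\begin{proposition}\label{FreePoint}
If $(L,N,a)$ is as in (\ref{Descent}), then $Q=L/N$ has a boundary with a free point.
\end{proposition}

\begin{proof}
The group $Q$ is generated by the $k$ degrees of $a$, and it has no nontrivial amenable normal subgroup. In particular, its center is trivial. By (\ref{Furstenberg}) there is a $Q$-boundary $X$ with amenable isotropy groups. The kernel of the action is amenable and normal, so the action is faithful.

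Suppose that $X$ has no free point. Then $X$ is the union of the closed fixed point sets of the countably many nontrivial elements of $Q$. By Baire's theorem, some $h\neq1$ fixes every point of a nonempty open set $V$.

Fix $x\in X$, and write the orbit $Qx$ as the union of an increasing sequence of nonempty finite sets $Y_m$. Let $Q_m$ be the pointwise stabilizer of $Y_m$. Applying (\ref{Compression}) to the uniform measure on $Y_m$, with $\varepsilon=1/|Y_m|$, we find $g\in Q$ such that $gY_m\subseteq V$. Thus $1\neq g^{-1}hg\in Q_m$. On the other hand, $\bigcap_mQ_m=\{1\}$, because $Qx$ is dense and the action is faithful. A decreasing sequence of nontrivial groups with trivial intersection cannot have a finite term. So every $Q_m$ is infinite.

Let $L$ act on $X$ through $Q$, regard $L^{\U}$ as a subgroup of $G^{\U}$, and set
$$
N'=\big\{g\in L^{\U}:\text{for each }y\in Qx,\ g(m)y=y\text{ for almost all }m\big\}.
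$$
This is a subgroup which contains $N$ and is normalized by $L$. It is small: if $g\in N'$, then almost all $g(m)$ lie in the isotropy group $L_x$, which is amenable because $N$ and $L_x/N=Q_x$ are. Hence $(LN',N',a)$ is a configuration. Its length is at most $\ell_N(a)=k$, and therefore equals $k$. Consequently, the cosets of $N$ and the cosets of $N'$ induce the same partition of $\supp(a)$.

Now apply (\ref{AlmostCentral}) to this configuration. We obtain $d_1,\dots,d_k\in\supp(a)$, one in each part of the partition, whose common centralizer $C$ in $N'$ has finite index. The images of $d_1,\dots,d_k$ generate $Q$. Let $\rho:N'\to Q^{\U}$ be the homomorphism induced by the quotient map $L\to Q$. If $g\in C$ then, for almost all $m$, the image of $g(m)$ is central in $Q$, and hence trivial. So $C\subseteq\ker\rho$, and $\rho(N')$ is finite.

However, each $y\in Qx$ lies in $Y_m$ for all large $m$. Therefore $\rho(N')$ contains the ultraproduct of the infinite groups $Q_m$, which is infinite. This contradiction finishes the proof.
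\end{proof}

\subsection{Reduction to amenable subgroups}

The last two propositions give a dichotomy for arbitrary ideals.

\begin{theorem}\label{Dichotomy}
Let $K$ be an infinite field, let $G$ be non-modular over $K$, and let $I$ be a nonzero ideal of $KG$. Then at least one of the following holds:
\begin{enumerate}[(i)]
\item $I\cap KH\neq0$ for some finitely generated amenable subgroup $H\leq G$;
\item there are $n\geq1$ and $c\in M_n(I)$ such that, for every $\lambda\in K$, the matrix $\lambda+c$ is not invertible in $M_n(KG)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(L,N,a)$ be given by (\ref{Descent}). If $L=N$, then (i) holds with $H=L$. Otherwise $Q=L/N$ is nontrivial, and it has a boundary with a free point by (\ref{FreePoint}). The element $a$ is $N$-minimal in $I^{\U}\cap KL=I\cap KL$, and its degrees generate $Q$. So (\ref{FreeCase}) provides $c\in M_n(I\cap KL)$ such that no matrix $\lambda+c$ is invertible over $KL$. By (\ref{Standard}.i), none is invertible over $KG$.
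\end{proof}

\begin{theorem}\label{Reduction}
Let $K$ be any field and let $G$ be non-modular over $K$. If $I$ is a nonzero ideal of $KG$ contained in $\Jac(KG)$, then $I\cap KH\neq0$ for some finitely generated amenable subgroup $H\leq G$.

Consequently, $KG$ is semiprimitive whenever $KH$ is semiprimitive for all finitely generated amenable subgroups $H\leq G$.
\end{theorem}

\begin{proof}
By (\ref{Standard}.ii), the ideal $\bar I=\bar K\otimes I$ lies in $\Jac(\bar KG)$. So $1+c$ is invertible for every square matrix $c$ over $\bar I$, and (\ref{Dichotomy}) yields a finitely generated amenable subgroup $H$ such that
$$
0\neq\bar I\cap\bar KH=\bar K\otimes(I\cap KH).
$$
The second assertion follows because $I\cap KH\subseteq\Jac(KH)$, by (\ref{Standard}.i).
\end{proof}

\subsection{Torsion-free groups}

It remains to study amenable groups in characteristic zero. By Amitsur's theorem (\cite{Amitsur}; see also \cite[Chapter 7]{PassmanBook}), if $\Q G$ is semiprimitive, then so is $KG$ for every field $K$ of characteristic zero. We may therefore work over $\Q$.

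We regard $\Q G$ as a subring of the reduced C*-algebra $C^*_r(G)$, whose canonical faithful tracial state is denoted by $\tau$. The next observation is an elementary variation on the analytic approach that goes back to Rickart \cite{Rickart}.

\begin{proposition}\label{SmallProjections}
If $H$ is a group with $\Jac(\Q H)\neq0$, then $C^*_r(H)$ contains projections of arbitrarily small positive trace.
\end{proposition}

\begin{proof}
Take $0\neq z\in\Jac(\Q H)$ and put $a=z^*z$. Then $a$ lies in $\Jac(\Q H)$ and is a nonzero positive element of $C^*_r(H)$. For every nonzero rational number $\lambda$, the element $\lambda-a$ is invertible in $\Q H$. So the spectrum $\Sigma\subseteq[0,\infty)$ of $a$ in $C^*_r(H)$ contains no positive rational number.

If $\Sigma$ were finite, the powers of $a$ would be linearly dependent over $\mathbb C$, and hence over $\Q$. But an algebraic element of the Jacobson radical is nilpotent, and a nonzero positive operator is not. Thus $\Sigma$ is infinite.

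Given $n$, choose $n$ points of $\Sigma$ and separate consecutive ones by rational numbers. This divides $\Sigma$ into $n$ nonempty clopen subsets. The corresponding spectral projections lie in $C^*_r(H)$, are nonzero, and add up to $1$. One of them has trace in $(0,1/n]$.
\end{proof}

For a countable group $G$, let $\underline EG$ be its classifying space for proper actions, let
$$
\mu_G:K_0^G(\underline EG)\to K_0(C^*_r(G))
$$
be the Baum--Connes assembly map, and let $\tau_*:K_0(C^*_r(G))\to\mathbb R$ be induced by the trace. Both maps are natural with respect to inclusions of subgroups \cite{MislinValette}. We need the following two results.

\begin{theorem}\label{Assembly}
Let $G$ be a countable group.
\begin{enumerate}[(i)]
\item \textup{(Higson and Kasparov \cite{HigsonKasparov})} If $G$ is amenable, then $\mu_G$ is an isomorphism.
\item \textup{(Atiyah \cite{Atiyah}, L\"uck \cite{Luck})} The range of $\tau_*\circ\mu_G$ lies in the subring of $\Q$ generated by the inverses of the orders of the finite subgroups of $G$. In particular, it lies in $\mathbb Z$ if $G$ is torsion-free.
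\end{enumerate}
\end{theorem}

We can now prove the main result of the paper.

\begin{theorem}\label{MainResult}
Let $G$ be a torsion-free group and let $K$ be a field of characteristic zero. Then $KG$ is semiprimitive.
\end{theorem}

\begin{proof}
We may assume that $K=\Q$. Let $H\leq G$ be finitely generated and amenable. By (\ref{Assembly}), every projection in $C^*_r(H)$ has integer trace, so $\Jac(\Q H)=0$ by (\ref{SmallProjections}). The conclusion follows from (\ref{Reduction}).
\end{proof}

Notice that the Baum--Connes conjecture is not assumed for $G$ itself. The same argument covers many groups with torsion.

\begin{theorem}\label{Torsion}
Let $K$ be a field of characteristic zero. Then $KG$ is semiprimitive in each of the following cases:
\begin{enumerate}[(i)]
\item every finitely generated amenable subgroup of $G$ is virtually torsion-free or residually finite;
\item $G$ is a subgroup of a countable group $G'$ for which $\underline EG'$ has a model with finitely many orbits of cells.
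\end{enumerate}
\end{theorem}

\begin{proof}
As before, it suffices to show that $\Jac(\Q H)=0$ for every finitely generated amenable subgroup $H\leq G$.

(i) If $H$ is residually finite, then $\Q H$ is a subdirect product of rational group algebras of finite groups, and these are semisimple. If $H$ has a torsion-free subgroup $H_0$ of finite index $d$, a choice of coset representatives embeds $C^*_r(H)$ in $M_d(C^*_r(H_0))$, preserving the normalized traces. By (\ref{Assembly}), the traces of projections in $C^*_r(H)$ then lie in $\frac1d\mathbb Z$, and (\ref{SmallProjections}) applies.

(ii) The equivariant K-homology of an orbit $G'/F$, with $F$ finite, is $K_*(C^*_r(F))$, which is finitely generated. By induction on the orbits of cells, $K_0^{G'}(\underline EG')$ is finitely generated. By (\ref{Assembly}.ii), the range of $\tau_*\circ\mu_{G'}$ is a finitely generated subgroup of $\Q$, so it lies in $\frac1d\mathbb Z$ for some $d$. Since $\mu_H$ is onto, naturality shows that the traces of projections in $C^*_r(H)$ lie in $\frac1d\mathbb Z$ as well. Again (\ref{SmallProjections}) applies.
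\end{proof}

\section{Application to Steinberg algebras}

We finish by transferring these results from isotropy groups to groupoids.

\subsection{Induced primitive ideals}

\textbf{In this section $\G$ is an ample groupoid, not necessarily Hausdorff, and $A_K(\G)$ is its Steinberg algebra over a field $K$.}

Thus $A_K(\G)$ is spanned by the characteristic functions of the compact open bisections of $\G$, and its product is convolution \cite{Steinberg1}. For a unit $x$ with isotropy group $G_x$, define
$$
\Gamma_x:A_K(\G)\to KG_x,\qquad \Gamma_x(f)=\sum_{g\in G_x}f(g)\,g.
$$
Following \cite{Demeneghi}, the ideal \emph{induced} by an ideal $I$ of $KG_x$ is
$$
\ind_x(I)=\{f\in A_K(\G):\Gamma_x(ufv)\in I\text{ for all }u,v\in A_K(\G)\}.
$$
It is clear from this formula that $\ind_x$ preserves intersections. We shall use the following facts.

\begin{theorem}\label{Induction}\hspace{1cm}
\begin{enumerate}[(i)]
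\item \textup{(Demeneghi \cite{Demeneghi})} If $J$ is an ideal of $A_K(\G)$, then each $\Gamma_x(J)$ is an ideal of $KG_x$, and $J=\bigcap_x\ind_x(\Gamma_x(J))$.
\item \textup{(\cite{Steinberg1,Demeneghi})} If $P$ is the annihilator of a simple $KG_x$-module $V$, then the $A_K(\G)$-module induced by $V$ is simple, and its annihilator is $\ind_x(P)$.
\end{enumerate}
\end{theorem}

We call the ideals $\ind_x(P)$ in (ii) the \emph{induced primitive ideals}.

\begin{proposition}\label{Transfer}
Let $J$ be an ideal of $A_K(\G)$ such that $KG_x/\Gamma_x(J)$ is semiprimitive, possibly zero, for every unit $x$. Then $J$ is an intersection of induced primitive ideals.
\end{proposition}

\begin{proof}
Each $\Gamma_x(J)$ is the intersection of the primitive ideals $P$ containing it. So $\ind_x(\Gamma_x(J))$ is the intersection of the corresponding ideals $\ind_x(P)$, and we conclude by (\ref{Induction}.i).
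\end{proof}

\subsection{Semiprimitivity}

\begin{theorem}\label{SteinbergMain}
Suppose that $K$ has characteristic zero and that all isotropy groups of $\G$ are torsion-free. Then, for every invariant set $Y$ of units, the ideal
$$
J_Y=\{f\in A_K(\G):f(\gamma)=0\text{ whenever the source of }\gamma\text{ lies in }Y\}
$$
is an intersection of induced primitive ideals. In particular this holds for the zero ideal, and $A_K(\G)$ is semiprimitive.
\end{theorem}

\begin{proof}
We claim that $J_Y=\bigcap_{x\in Y}\ind_x(0)$. Since $J_Y$ is an ideal on which $\Gamma_x$ vanishes for $x\in Y$, it is contained in the intersection. Conversely, suppose that $f(\gamma)\neq0$, where $\gamma$ has source $x\in Y$. If $U$ is a compact open bisection containing $\gamma$, then the function $1_{U^{-1}}f\,1_{U^{-1}U}$ takes the value $f(\gamma)$ at $x$. So $f\notin\ind_x(0)$, which proves the claim.

By (\ref{MainResult}), the zero ideal of $KG_x$ is an intersection of primitive ideals. Hence each $\ind_x(0)$ is an intersection of induced primitive ideals.
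\end{proof}

The same proof works when the isotropy groups are as in (\ref{Torsion}). For inverse semigroups we obtain the following.

\begin{corollary}
If all maximal subgroups of an inverse semigroup $S$ are torsion-free, then $KS$ is semiprimitive for every field $K$ of characteristic zero.
\end{corollary}

\begin{proof}
By a theorem of Domanov (\cite{Domanov}; see also \cite{Steinberg2}), $KS$ is semiprimitive whenever the group algebras of all maximal subgroups of $S$ are. Now apply (\ref{MainResult}).
\end{proof}

Our last statement identifies what is left of the problem, in every characteristic.

\begin{theorem}
For a field $K$, the following are equivalent:
\begin{enumerate}[(i)]
\item $KH$ is semiprimitive for every finitely generated amenable group $H$ which is non-modular over $K$;
\item $KG$ is semiprimitive for every group $G$ which is non-modular over $K$;
\item for every ample groupoid $\G$ whose isotropy groups are non-modular over $K$, the induced primitive ideals of $A_K(\G)$ have zero intersection.
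\end{enumerate}
\end{theorem}

\begin{proof}
That (i) implies (ii) is (\ref{Reduction}). That (ii) implies (iii) is (\ref{Transfer}) with $J=0$. Finally, (i) is a special case of (iii), since a group is an ample groupoid with a single unit.
\end{proof}

\end{document}
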